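\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}\def\EE{\mathbb{E}}\def\KK{\mathbb{K}}
\def\Mod{{\rm Mod}}\def\GL{{\rm GL}}\def\Aut{{\rm Aut}}\def\Out{{\rm Out}}
\def\oM{\overline{M}}\def\s{\mathfrak{s}}\def\sltwo{\mathfrak{sl}_2(\R)}

\begin{document}

\title[Representations of finite index subgroups]
{Low-dimensional linear representations of finite index subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Korkmaz and of Franks and Handel, the mapping class group of a surface of genus $g\geq3$ has no nontrivial complex representation of dimension less than $2g$. We find the sharp analogue for all subgroups of finite index, when the surface is closed and $g$ is large: every representation of dimension at most $2g-3$ has finite image. The Prym representation has dimension $2g-2$ and infinite image. We deduce the same finiteness for homomorphisms to $\Aut(F_n)$ and $\Out(F_n)$.
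\end{abstract}

\maketitle
\setcounter{secnumdepth}{1}

\section{Introduction}

Throughout, $S$ is a closed oriented surface of genus $g$ and $\Mod(S)$ is its mapping class group. Korkmaz~\cite{k} and Franks--Handel~\cite{fh} showed that for $g\geq3$ and $n\leq 2g-1$ every homomorphism $\Mod(S)\to\GL(n,\C)$ is trivial. Representations have since been classified up to dimension $3g-3$ by Kaufmann, Salter, Zhang and Zhong~\cite{kszz}, and up to $4g-4$ by Brevidelli~\cite{brev}. Kim and Wan~\cite{kw} proved that in large genus the irreducible ones of polynomial dimension factor through the symplectic group.

These results use the braid relation and the conjugacy of nonseparating Dehn twists. Both are lost in a subgroup $\Gamma$ of finite index, and the extension to such subgroups is posed as a problem in~\cite{kszz}. For general $\Gamma$, Farb, Lubotzky and Minsky~\cite{flm} showed that no representation of dimension less than $2\sqrt{g-1}$ is faithful.

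One cannot ask for a trivial image here, since every finite group is a quotient of a subgroup of a finite symmetric group and $\Mod(S)$ has many finite quotients. Nor can one keep the bound $2g-1$. A subgroup of finite index acts on the anti-invariant homology of an unbranched double cover of $S$, and this Prym representation has dimension $2g-2$ and infinite image~\cite{loo}. We prove that nothing smaller has infinite image.

\begin{Theorem}\label{thm:1}
There is a number $g_0$ with the following property. Let $g\geq g_0$, let $\Gamma$ be any subgroup of finite index in $\Mod(S)$, and let $n\leq 2g-3$. Then every homomorphism $\phi:\Gamma\to\GL(n,\C)$ has finite image.
\end{Theorem}

The bound on $n$ is optimal, and $g_0$ does not depend on $\Gamma$. Some lower bound on the genus is necessary: the statement fails for $n=1$ in genus two, and a counterexample in genus four has been announced (see~\cite[\S1]{kw}). Our proof gives no explicit value of $g_0$, and it does not cover surfaces with boundary or marked points.

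\begin{Corollary}\label{cor}
For $g$, $\Gamma$ and $n$ as in Theorem~\ref{thm:1}, every homomorphism from $\Gamma$ to $\Aut(F_n)$ or to $\Out(F_n)$ has finite image.
\end{Corollary}

Let $M_\Gamma$ be the quotient of Teichm\"uller space by $\Gamma$. Theorem~\ref{thm:1} is deduced from the next two statements, following the scheme that Landesman and Litt~\cite{ll} used for representations of surface groups. The first is the heart of the paper.

\begin{Theorem}\label{thm:vhs}
Let $g$ be large and let $\Gamma$ be torsion-free of finite index. A polarized complex variation of Hodge structure on $M_\Gamma$ whose monodromy is not unitary has rank at least $2g-2$.
\end{Theorem}

The second cannot be avoided, because the case $n=1$ of Theorem~\ref{thm:1} is Ivanov's conjecture that $\Gamma$ has finite abelianization.

\begin{Theorem}\label{thm:h1}
Let $g$ be large and let $\Gamma$ have finite index. Then $H^1(\Gamma;U)=0$ for every finite-dimensional unitary representation $U$ of $\Gamma$.
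\end{Theorem}

As in~\cite{flm,fh,k}, we exploit commuting subgroups supported on disjoint subsurfaces. In place of conjugacy we move subsurfaces by a random element of $\Mod(S)/\Gamma$. Subsurfaces that meet only in disks then behave almost like disjoint ones (Lemma~\ref{lem:move}). This is an argument of de Finetti type, in the spirit of the work of Gohm and K\"ostler~\cite{gk} on braid groups. The Hodge index theorem, used somewhat as in Nori's weak Lefschetz theorem~\cite{nori}, shows that a definite proportion of four-holed spheres act nontrivially. We then build the surface from bands and show that each band contributes one dimension. This loses a constant at the start. To recover it, we identify the contribution of a planar subsurface with homology in a local system of rank one.

\section{Algebraic preliminaries}

\begin{lemma}\label{lem:sl2}
Let $\dim_\C V=n$ and let $\s_1,\dots,\s_k\subset\mathfrak{gl}(V)$ be commuting copies of $\sltwo$. Then $2k\leq n$ and $\sum\dim\s_iV\leq n\log_2n$.
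\end{lemma}
\begin{proof}
An irreducible summand on which $j$ of the $\s_i$ act nontrivially has dimension at least $2^j\geq2j$.
\end{proof}

The next lemma is standard; compare~\cite{b}. It applies to the Dehn twist $t_c$ whenever a component of the complement of $c$ has genus at least three.

\begin{lemma}\label{lem:central}
Let $t$ be central in a perfect group $G$. In a finite-dimensional representation of $G$, the eigenvalues of $t$ are roots of unity. If $\alpha$ is a cocycle with values in a unitary representation of $G$, then $\alpha(t)$ is orthogonal to the vectors fixed by $t$.
\end{lemma}
\begin{proof}
For the first claim, take the determinant on a generalized eigenspace. For the second, $(a-1)\alpha(t)=(t-1)\alpha(a)$ shows that the $t$-fixed part of $\alpha(t)$ is $G$-fixed. The $G$-fixed part of $\alpha$ is a homomorphism, so it vanishes.
\end{proof}

\begin{lemma}\label{lem:array}
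Let $W_{ij}$, $i,j\geq0$, be random subspaces of a vector space. Suppose that the expected dimension of any finite sum of them is unchanged when increasing maps are applied to the two indices, and is at most $C(r+l)$ for a block of $r$ rows and $l$ columns. Then almost surely $W_{00}$ lies in the sum of the other $W_{ij}$.
\end{lemma}
\begin{proof}
Write $d(A|B)=\EE\dim (A+B)/B$. Let $\varepsilon$ be the infimum of $d(W_{00}|B)$ over finite sums $B$ of the other spaces. Among columns of height $k$, let $\Delta_k(l)$ be the value of $d$ for one column given $l$ others. This does not depend on their positions, and it decreases with $l$.

Take a block with $r$ rows and $2N$ columns, and an entry $(a,b)$ with $b<N$. Keep only the $k$ rows of index at least $a$. Let $T_j$ be the sum of the $j$-th column, and let $T'$ be the sum of the $b$-th column without $W_{ab}$. Then
\begin{align*}
\varepsilon&\leq d(W_{ab}|T'+T_{>b})\leq d(T_b|T_{>b})-d(T'|T_{\neq b})\\
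&\leq\Delta_k(N)-\Delta_k(2N-1)+d(W_{ab}|T'+T_{\neq b}).
\end{align*}
Summed over $(a,b)$, the last terms give at most $C(r+2N)$. Letting $N\to\infty$ we get $r\varepsilon\leq2C$. Hence $\varepsilon=0$.
\end{proof}

A \emph{dilation} of ratio $x\neq0$ is an affine map $u\mapsto xu+y$, with $x$ a scalar.

\begin{lemma}\label{lem:dil}
Let $d_1,d_2,\dots$ be a random sequence of dilations of an affine space in characteristic zero, given up to affine isomorphism. Suppose that its law is invariant under the moves $(d_i,d_{i+1})\mapsto(d_i^{-1}d_{i+1}d_i,\,d_i)$. Suppose also that almost surely two of the $d_i$ have ratios different from $1$ and the same fixed point. Then almost surely all the $d_i$ have a common fixed point.
\end{lemma}
\begin{proof}
Let $u_i$ be the fixed point of $d_i$ when its ratio is not $1$. The inverse move shifts a term to the left without changing it. So the pattern of coincidences among the $u_i$ has the same law on every subsequence. Give the distinct points independent uniform labels in $(0,1)$, and use the label $0$ when $u_i$ is undefined. By the theorem of de Finetti and Ryll-Nardzewski~\cite{rn}, the labels are conditionally independent and identically distributed. Thus every point $u$ has a frequency $\nu(u)$ in the sequence, and $\nu(u)>0$ if $u$ occurs twice. In particular $\nu\neq0$.

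The moves do not change $\nu$. Moving $d_i$ to the right past $d_k$ puts $d_i^{-1}u_k$ in position $k-1$. Hence $\EE\,\nu(d_i^{-1}u_k)=\EE\,\nu(u_{k-1})$, where undefined terms count as zero. Averaging over $k$ gives
\[
\EE\sum_u\nu(u)\nu(d_i^{-1}u)=\EE\sum_u\nu(u)^2.
\]
By the Cauchy--Schwarz inequality, $d_i$ preserves $\nu$. So every $d_i$ fixes the barycenter of the finite set on which $\nu$ is largest.
\end{proof}

\section{Mapping class groups, graphs and moduli spaces}

See~\cite{fm} for general facts on mapping class groups. From now on $C$ denotes absolute constants.

Let $Q$ be a compact connected oriented surface of genus $h$. A finite graph or a subsurface in its interior is \emph{nonseparating} if its complement is connected. If $Q$ has at most one boundary component, this is equivalent to injectivity on first homology. A \emph{piece} is a nonseparating four-holed sphere. A \emph{theta graph} is a planar ribbon graph with two vertices, its poles, in which every edge joins the poles. The \emph{boundary curves} of a graph are those of its regular neighborhood.

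We use the change of coordinates principle constantly: a ribbon graph with at most $h$ edges has a nonseparating embedding in $Q$, and any two such embeddings differ by a diffeomorphism fixing $\partial Q$.

Let $U$ be a unitary representation of $\Mod(Q)$ and let $A$ be a nonseparating graph. Denote by $U_A$ the space of vectors fixed by all mapping classes supported off $A$, and by $\Pi_A$ the orthogonal projection onto it. A vector of $U_A$ can be carried by a diffeomorphism to any other nonseparating embedding of the ribbon graph $A$, and the result does not depend on the diffeomorphism. If $A\cup B$ is a nonseparating graph, $v\in U_A$ and $w\in U_B$, then $\langle v,w\rangle$ depends only on the ribbon graph $A\cup B$.

\begin{lemma}\label{lem:move}
Let $A\cup B$ be a nonseparating graph with $k\leq h/10$ edges. Let $v\in U_A$ and $w\in U_B$ be unit vectors, and put $\eta=Ck^2/\sqrt h$.
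\begin{enumerate}
\item Suppose that $A\cap B$ is the disjoint union of a forest and a union $D$ of components of $A\cup B$. Then $\langle v,w\rangle$ changes by at most $\eta$ if $A$ and $B$ are re-embedded so that they meet only in $D$, with nonseparating union.
\item Suppose that $A\cap B$ collapses onto the disjoint union of a connected graph $K$ and some points. Then $|\langle v,t_cw-w\rangle|\leq\eta$ for each boundary curve $c$ of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{swap} exchanges two neighboring half-edges at a vertex, one in $A\setminus B$ and the other on an edge $e$ of $B\setminus A$. It does not change the ribbon graphs $A$ and $B$. We claim that it changes $\langle v,w\rangle$ by at most $C/\sqrt h$.

Replace $e$ by $2N$ parallel edges, $N=\lfloor h/4\rfloor$, and put the half-edge of $A$ in the middle of this bundle. We get $2N$ copies of $B$ and corresponding vectors $w_1,\dots,w_{2N}$. The first $N$ have the old inner product with $v$, and the last $N$ have the new one. Moreover $\langle w_i,w_j\rangle$ is the same for all $i<j$. So the averages of the two halves have squared distance $\frac2N(1-{\rm Re}\langle w_1,w_2\rangle)\leq 4/N$. This proves the claim.

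For (1), contract the forest. After $O(k^2)$ swaps the half-edges of $A$ are consecutive at each resulting vertex, and an isotopy separates $A$ from $B$ there.

For (2), we reduce in the same way to $A\cap B=K$. Slide all the ends of $B\setminus K$ that are attached along $c$ once around $c$, making a swap whenever one of them passes an end of $A\setminus K$. After $O(k^2)$ swaps we are back at the same ribbon graph, and the neighborhood of $B$ has been mapped to itself by $t_c$.
\end{proof}

Given a ribbon graph $K$, form $K[s]$ by cutting each edge into $s$ segments and replacing each segment by two parallel edges. A \emph{route} for an edge is a word in $(\Z/2)^s$, and a choice of routes for all edges gives a copy of $K$ in $K[s]$. Suppose that two copies use the same routes on a subgraph $K_0$ and different routes on every other edge. Then their intersection collapses onto $K_0$ and some points.

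Now let $\Gamma$ be a normal subgroup of finite index contained in the level three subgroup. The normalization $\oM_\Gamma$ of the Deligne--Mumford compactification $\oM_g$ in $M_\Gamma$ is a projective orbifold. The local fundamental groups of $M_\Gamma$ at its boundary consist of multitwists. We need the following results of Harer and Faber; see~\cite{h83} and~\cite[Theorem 2.1]{gkm}.

\begin{theorem}\label{thm:nef}
For $g\geq4$, the space $H^2(\oM_g;\R)$ is spanned by the Hodge class $\lambda$ and the boundary classes $\delta_j$. The class $\lambda$ is nonzero on the mapping class group of a one-holed subsurface of genus four. If $a\lambda-\sum b_j\delta_j$ is nef, then $0\leq b_j\leq2b_0$ and $a\geq12b_0-b_1$. Here $b_0$ is the degree on the boundary curve $\oM_{0,4}$ determined by a piece. In particular $a>0$ unless the class is zero.
\end{theorem}

\section{Unitary representations}

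This section proves Theorem~\ref{thm:h1}. By Shapiro's lemma we may take $\Gamma=\Mod(S)$. We first find a cocycle of polynomial size.

\begin{proposition}\label{prop:poly}
Let $g\geq6$ and suppose that $H^1(\Mod(S);U)\neq0$. Let $\Theta\subset S$ be a connected nonseparating graph with at most $g$ edges. There is a cocycle $\alpha$ with values in $U$ or $\overline U$ such that
\begin{enumerate}
\item the $2$-cocycle ${\rm Im}\langle\alpha(a),a\alpha(b)\rangle$ represents $\pm\lambda$, and
\item $\|\alpha(t_c)\|\leq g^{C_0}$ for every boundary curve $c$ of every subgraph of $\Theta$.
\end{enumerate}
Here $C_0$ is an absolute constant.
\end{proposition}
\begin{proof}
STEP 1: a holomorphic map. A nonzero class defines an affine isometric action on $U$. By Lemma~\ref{lem:central}, Dehn twists act with finite order. Selberg's lemma gives a subgroup $\Gamma'$, as at the end of the last section, whose image is torsion-free. The class then extends over $\oM_{\Gamma'}$.

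By Hodge theory, after conjugating $U$ if necessary, its $(1,0)$-part is a nonzero closed holomorphic form invariant under $\Mod(S)$. A primitive is a holomorphic map $f$ from Teichm\"uller space to $U$, equivariant for an affine isometric action. The form $\omega=\frac i{2\pi}\partial\bar\partial\|f\|^2$ is semipositive and nonzero on $\oM_{\Gamma'}$, and it is invariant under the deck group. By Theorem~\ref{thm:nef} we may scale $f$ so that $[\omega]=\lambda-\sum b_j\delta_j$ with $b_j\geq0$.

For any point $X$ of Teichm\"uller space put $\alpha(a)=f(aX)-f(X)$. Integrating the constant symplectic form of $U$ over affine triangles shows that (1) holds, up to an absolute factor. We must choose $X$.

By the $\partial\bar\partial$-lemma, $\omega$ is the curvature of an invariant metric $\|\cdot\|_\omega$ on $\lambda-\sum b_j\delta_j$. Let $\|\cdot\|_H$ be the Hodge metric on $\lambda$. For a local frame $\tau$ of $\lambda$ put
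\[
u=-\log\|\tau\|_\omega^2,\qquad \varphi=u+\log\|\tau\|_H^2 .
\]
Then $\varphi$ is a continuous function on $M_g$, and $u-\|f\|^2$ is pluriharmonic. Since $b_j\geq0$, the function $u$ is plurisubharmonic across the boundary.

We take for $\tau$ the wedge product of the differentials normalized on a system of $A$-cycles. Then $\|\tau\|_H^{-2}$ is a constant times the Gram determinant of $g$ fixed real cohomology classes. So $\log\|\tau\|_H^2$ changes by at most $g\log K$ under a $K$-quasiconformal map.

STEP 2: a maximum principle. Fix a small constant $\varepsilon_0$. In a hyperbolic surface, remove from the collar of each geodesic shorter than $\varepsilon_0$ the part between the two circles of length $\varepsilon_0$, and glue these circles with any twist. Call the resulting Riemann surfaces \emph{standard}. They carry conformal metrics of area $O(g)$, uniformly bi-Lipschitz to metrics of bounded geometry. So their essential annuli have modulus $O(g)$, and $\varphi$ is bounded on them. Choose a standard $X_0$ at which $\varphi$ is within $1$ of its supremum over standard surfaces.

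We claim that if all essential annuli of $X$ have modulus at most $\mu\geq2$, then
\begin{equation}\label{eq:max}
\varphi(X)\leq\varphi(X_0)+Cg\log\mu .
\end{equation}
Replace the removed parts of $X$ by flat cylinders of arbitrary length and twist. This gives a plumbing family of stable curves over a closed polydisk. It contains $X$, and it is standard over the distinguished boundary. If the span of the $A$-cycles contains the vanishing cycles, then $\tau$ is a frame over the whole polydisk. So $u(X)\leq u(X')$ for some standard $X'$ in the family. The surfaces $X$ and $X'$ are $C\mu^2$-quasiconformally equivalent, and~\eqref{eq:max} follows.

STEP 3: twists. Let $c$ be the core of an annulus $\{0<y<1/E\}/\Z$ in $X_0$, with $E\geq2$. Deform the annulus by $x+iy\mapsto x+\theta y$, where ${\rm Im}\,\theta>0$. In the coordinate $\zeta=(\theta-i)/(\theta+i)$ this is a holomorphic disk centered at $X_0$. It passes through $t_c^{\pm1}X_0$ at a point $\zeta_1$ with $1-|\zeta_1|^2=4/(E^2+4)$.

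On the circle of radius $(1+|\zeta_1|)/2$ the dilatation is at most $CE^2$. There $u-u(0)\leq Cg\log(gE)$, by~\eqref{eq:max}. The mean of $\|f-f(0)\|^2$ over this circle equals that of $u-u(0)$. The Poisson formula now gives $\|\alpha(t_c)\|^2\leq CE^2g\log(gE)$.

STEP 4: the marking. Triangulate $X_0$ with $O(g)$ edges of bounded length, remove a triangle, and collapse the rest to a spine. The arcs dual to the edges outside a maximal tree cut the holed surface into a disk. A curve meeting these arcs $N$ times is homotopic to a loop of length $O(gN)$.

Likewise enlarge $\Theta$ to a spine of $S$ minus a disk. Each curve $c$ in (2) meets the dual arcs at most $2g$ times. By~\cite{mstw}, two systems of $2g$ disjoint arcs can be made to cross $O(g^4)$ times by a homeomorphism fixing the boundary. So $X_0$ has a marking in which each $c$ has length $\ell=O(g^6)$. In bounded geometry the extremal length of $c$ is $O(\ell^2)$. Hence Step 3 applies with $E=O(g^{12})$.
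\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:h1}}
Suppose that it fails for a sequence of genera tending to infinity. Let $K$ be the union of a chain of eight curves. It is a spine of a one-holed surface of genus four, with mapping class group $G$. Each of the nine Humphries curves $c$ is a boundary curve of a proper connected subgraph $K_c$.

Fix an integer $L\geq10C_0+5$ and let $s=\lceil\log_2g\rceil$. Put $\Theta_0=K$ and $\Theta_l=\Theta_{l-1}[s]$. The size of $\Theta_L$ is polynomial in $\log g$. Embed it in $S$ and take $\alpha$ from Proposition~\ref{prop:poly}. Choose all routes at random. This gives nested copies $\Theta_0\subset\dots\subset\Theta_L$ and projections $\Pi_l=\Pi_{\Theta_l}$, which commute with the twists $t_c$ of $\Theta_0$. We claim that
\begin{equation}\label{eq:bessel}
\EE\|\Pi_{l-1}(t_c-1)^{k+1}\alpha(t_c)\|^2\leq g^{-1/5}\,\EE\|\Pi_l(t_c-1)^k\alpha(t_c)\|^2 .
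\end{equation}

Fix all choices except the routes in $\Theta_l$ of the edges of $\Theta_{l-1}$ outside $K_c$. This fixes $c$ and $z=\Pi_l(t_c-1)^k\alpha(t_c)$. Adding one and the same word to all these routes divides the remaining choices into classes of size $N=2^s$. Within a class, let $v_1,\dots,v_N$ be the values of $(t_c-1)\Pi_{l-1}z$. Lemma~\ref{lem:move}(2) gives $|\langle v_i,v_j\rangle|\leq2\eta\|z\|^2$ for $i\neq j$, with $\eta=g^{-1/2+o(1)}$. Therefore
\[
\frac1N\sum\|v_j\|^2=\Big\langle\frac1N\sum v_j,(t_c-1)z\Big\rangle\leq2\Big(\frac4N+2\eta\Big)^{1/2}\|z\|^2,
\]
which proves~\eqref{eq:bessel}.

So for some copy of $K$, the cocycle $\beta=\Pi_0\alpha|_G$ satisfies $(t_c-1)^L\beta(t_c)\to0$ for all nine curves. The difference $\alpha|_G-\beta$ is a coboundary, because a group commuting with $G$ acts on $U_K^\perp$ without fixed vectors. Evaluate Proposition~\ref{prop:poly}(1) on a fixed $2$-cycle of $G$ on which $\lambda\neq0$. It follows that $D=\max_c\|\beta(t_c)\|$ is bounded away from zero.

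An ultralimit of $\beta/D$ is then a nonzero cocycle of $G$ in a Hilbert space. Its value on each generator $t_c$ is killed by $(t_c-1)^L$, and hence is fixed by $t_c$. By Lemma~\ref{lem:central} all these values are zero, a contradiction. \qed

\section{Active subsurfaces}

In this section and the next, $\phi:\Gamma\to\GL(V)$ is the monodromy of a polarized complex variation of Hodge structure of rank $n$, and $\phi$ is not unitary. The polarization is an invariant nondegenerate Hermitian form on $V$, and orthogonality in $V$ refers to this form. We shrink $\Gamma$ so that it is normal, lies in the level three subgroup, and its multitwists act unipotently. This is possible by Lemma~\ref{lem:central}, applied to the induced representation.

Let $R\subset S$ be a connected essential subsurface with $\chi(R)<0$. Let $\Gamma_R$ consist of the elements of $\Gamma$ supported in $R$, and let $\mathfrak g(R)$ be the Lie algebra of the real Zariski closure of $\phi(\Gamma_R)$. Regard the boundary components of $R$ as marked points. Then $\Gamma_R$ defines a finite cover $M_R$ of the moduli space of $R$, with compactification $\oM_R$ as before.

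The following theorem collects standard facts on limit variations~\cite{schmid,ck}, their summands~\cite{del}, and Hodge bundles~\cite{ff,gglr}. Results stated for real variations are applied to $\sigma\oplus\bar\sigma$.

\begin{theorem}\label{thm:hodge}
Let $\sigma$ be a subrepresentation of $\phi|_{\Gamma_R}$.
\begin{enumerate}
\item Every composition factor of $\sigma$ underlies a polarized variation on $M_R$.
\item The Griffiths bundle $\bigotimes_p\det F^p$ of their sum extends canonically to a nef $\Q$-line bundle $L$ on $\oM_R$. It is numerically trivial if and only if all the factors are unitary.
\item For $R'\subset R$, the pull-back of $L$ to the boundary stratum $\oM_{R'}$ is numerically the Griffiths bundle of a variation with the composition factors of $\sigma|_{\Gamma_{R'}}$.
\end{enumerate}
\end{theorem}

Call $R$ \emph{active} for $\sigma$ if some composition factor of $\sigma|_{\Gamma_R}$ is not unitary. If $\sigma$ is not mentioned, it is $\phi$. A subsurface containing an active one is active.

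We note that $R$ is active for $\sigma$ if and only if some copy of $\sltwo$ in $\mathfrak g(R)$ acts nontrivially in $\sigma$. Indeed, variations of rank one are unitary. So the real Zariski closure of the semisimplified monodromy is reductive, and the center of its identity component is compact. The assertion now follows from Levi's theorem.

\begin{lemma}\label{lem:fib}
Let $R'$ be obtained from $R$ by removing a pair of pants that contains two boundary components $x,y$ of $R$. Suppose that $R'$ is inactive, and that $L$ has degree zero on a complete curve along which only $x$ moves, on a fixed smooth marked curve. Then $R$ is inactive.
\end{lemma}
\begin{proof}
Take the Stein factorization of the map on $\oM_R$ that forgets $x$. Its fibers are connected curves, and the nef bundle $L$ has degree zero on all their components. Every fiber meets the image of $\oM_{R'}$. So any two points are joined by a connected chain of curves of degree zero. A nef line bundle with this property is numerically trivial~\cite[Theorem 2.4]{nef}.
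\end{proof}

\begin{proposition}\label{prop:handles}
If no piece is active, then $n\geq2g$.
\end{proposition}
\begin{proof}
The sum of the deck translates of $L$ on $\oM_\Gamma$ comes from a nonzero nef class on $\oM_g$ with $b_0=0$. By Theorem~\ref{thm:nef} this class is $a\lambda$ with $a>0$. So some one-holed torus is active, and $L$ has degree zero on every curve on which $\lambda$ has. By Lemma~\ref{lem:fib}, two one-holed tori in a common two-holed torus are both active or both inactive.

Any two one-holed tori are connected by such steps. Indeed, the curves meeting a given curve once are connected through disjoint pairs, up to twisting about that curve~\cite{h85}. Also, any two nonseparating curves are joined by a sequence in which neighbors meet once~\cite[Theorem 3.1]{k}. Hence $g$ disjoint one-holed tori are all active, and Lemma~\ref{lem:sl2} applies.
\end{proof}

\begin{lemma}\label{lem:index}
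Let $R$ be a nonseparating sphere with $m\geq5$ holes, active for $\sigma$. Choose two holes at random, take a pair of pants containing them, and move it by a random element of $\Mod(R)/\Gamma_R$. Its complement in $R$ is inactive with probability at most $4/m$.
\end{lemma}
\begin{proof}
Let $\beta$ be this probability. Let $\beta_2$ be the probability that two random disjoint such pairs of pants both have inactive complement. Let $\pi:\oM_R\to\oM_{0,m}$ be the Galois cover.

Fix two holes $x,y$. Let $Z\subset\oM_{0,m}$ be the surface on which $x,y$ move while the other $m-2$ points $z_i$ stay fixed. It is $\C{\rm P}^1\times\C{\rm P}^1$ blown up at the points $(z_i,z_i)$. The curves $A_i=\{x=z_i\}$ and $B_i=\{y=z_i\}$ have square $-1$. We have $A_iB_j=1$ for $i\neq j$, and the other products vanish.

Each boundary divisor of $\oM_R$ over $\{x=z_i\}$ is the image of some $\oM_{R'}$, and distinct ones are disjoint. Let $D$ be the part of $\pi^*\sum(A_i+B_i)$, on the normalized preimage of $Z$, that lies in divisors with $R'$ inactive. Suppose that $D^2>0$ on some component of this preimage. Since $LD=0$, the Hodge index theorem makes $L$ numerically trivial on that component. Then Lemma~\ref{lem:fib} makes $R$ inactive. Hence $D^2\leq0$.

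Dividing by $\deg\pi$ and averaging over $x,y$ gives
\[
-2(m-2)\beta+2(m-2)(m-3)\beta_2\leq0 .
\]
Now take $k=\lfloor m/2\rfloor$ random disjoint pairs of pants. The second moment inequality gives $(k\beta)^2\leq k\beta+k(k-1)\beta_2$. So $k\beta\leq1+\frac{k-1}{m-3}$, which implies $\beta\leq4/m$.
\end{proof}

\begin{proposition}\label{prop:density}
There are absolute constants $C_1,c_1>0$ such that the following holds. Let $Q\subset S$ have large genus $h$, and let $\sigma$ be a subrepresentation of $\phi|_{\Gamma_Q}$ for which some piece of $Q$ is active. Take disjoint pieces $X_0,\dots,X_r$ with nonseparating union in $Q$, where $r\leq h^{1/6}$, and move them by a random element of $\Mod(Q)/\Gamma_Q$. Then
\[
\Pr(X_1,\dots,X_r\text{ inactive}\mid X_0\text{ active})\leq C_1/r .
\]
Moreover $\Pr(X_1\text{ active}\mid X_0\text{ active})\geq c_1$, and $\dim\sigma\geq c_1h/2$.
\end{proposition}
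\begin{proof}
Let $D$ be the event that $X_1,\dots,X_r$ are inactive. Put $p=\Pr(X_0\text{ active})$ and $q=\Pr(D,\ X_0\text{ active})$. Fix $s$ with $N=2^s>\binom{3s+4}4$.

Let $K$ be a planar rose with three petals. Embed $K[s]$ as a nonseparating graph in the complement of $X_1,\dots,X_r$. Its neighborhood $R$ is a sphere with $m=3s+4$ holes. Since $\prod_{j=5}^m(1-4/j)=\binom m4^{-1}$, Lemma~\ref{lem:index} gives
\[
\Pr(D,\ R\text{ active})\leq(N-1)q .
\]

Using the same route on all three petals, we get pieces $Y_1,\dots,Y_N\subset R$ whose spines meet pairwise in forests. If $Y_i$ and $Y_j$ were disjoint, then $\Pr(D,\ Y_i,Y_j\text{ active})$ would be at most $p/(r+1)$, by the symmetry among $Y_j,X_1,\dots,X_r$. Apply Lemma~\ref{lem:move}(1) to indicator functions in $L^2(\Mod(Q)/\Gamma_Q)$. It shows that the true value is at most $p/(r+1)+Cr^2p/\sqrt h\leq Cp/r$. Hence
\[
\Pr(D,\ R\text{ active})\geq Nq-CN^2p/r .
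\]
The two estimates give $q\leq C_1p/r$.

Taking $r=\lceil2C_1\rceil$ yields $c_1$. So some family of $\lfloor h/3\rfloor$ disjoint pieces has at least $c_1h/4$ active members, and Lemma~\ref{lem:sl2} bounds $\dim\sigma$.
\end{proof}

For a piece $X\subset S$, let $V_X$ be the sum of the spaces $\s V$, over all copies $\s$ of $\sltwo$ in $\mathfrak g(X)$ with $\dim\s V\leq\sqrt g$. For a subsurface $R$, let $V_R$ be the sum of the $V_X$ over the pieces of $S$ contained in $R$. Note that $V_{\gamma X}=\phi(\gamma)V_X$ for $\gamma\in\Gamma$.

\begin{lemma}\label{lem:orth}
Let $g$ be large and $n\leq2g$.
\begin{enumerate}
\item If $V_X\neq0$, the Hermitian form has rank at least two on $V_X$.
\item If $X,Y$ are disjoint pieces with nonseparating union, then $V_X\perp V_Y$.
\item In a family of disjoint pieces, $o(g)$ members are active with $V_X=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
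The space $\s V$ is an orthogonal complement to the vectors killed by $\s$, which gives (1). If $\s$ occurs in the definition of $V_X$, then $\s V$ is a representation of $\Gamma_{S\setminus X}$ of dimension at most $\sqrt g$. By Proposition~\ref{prop:density}, $Y$ is inactive for it. So every copy $\s'$ of $\sltwo$ in $\mathfrak g(Y)$ kills $\s V$, and $\s'V\perp\s V$. Finally, (3) follows from the second bound in Lemma~\ref{lem:sl2}.
\end{proof}

\section{The rank of a variation of Hodge structure}

We now prove Theorem~\ref{thm:vhs}. Suppose that there are counterexamples, with $n\leq2g-3$, for a sequence of genera tending to infinity. Fix a nonprincipal ultrafilter on this sequence. Limits, and the words ``for large $g$'', refer to it.

By Proposition~\ref{prop:handles} there are active pieces. Fix a piece $X_0$ and put $Q=S\setminus X_0$. Let $\PP$ be the uniform measure on the elements $x\in\Mod(S)/\Gamma$ for which $xX_0$ is active. From now on $V_X$ and $V_R$ denote the random subspaces $V_{xX}$ and $V_{xR}$. This family is defined up to a simultaneous isometry, and its law is invariant under $\Mod(Q)$.

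\subsubsection{A limit surface}
Let $P$ be the half-strip $[0,\infty)\times[-1,1]$ with small disks around the points $(j,0)$, $j\geq1$, removed. We call these the holes $1,2,\dots$, and we call the middle third of the left side the hole $0$. Take two connected one-ended surfaces $F',F''$ of infinite genus. Glue $F'$ to the top and the bottom of $P$, and glue $F''$ to all the holes. This gives an oriented surface $F$. A piece of $F$ is a four-holed sphere whose first homology injects into that of $F$.

We use the following arcs and pieces.
\begin{itemize}
\item For $i<j$, the arcs $e^+_{ij}$ and $e^-_{ij}$ join the holes $i$ and $j$ in $P$, passing above and below the holes in between. We put $e_j=e^\pm_{j-1,j}$.
\item $\gamma_j$ is the vertical segment from top to bottom that crosses $e_j$.
\item $Y_i\subset P$ is the convex piece around the holes $i+1,i+2,i+3$.
\end{itemize}

For each $g$, choose a one-holed subsurface $\Sigma\subset Q$ of genus $\lfloor g/2\rfloor$. Embed in $\Sigma$, as a nonseparating subsurface, a compact part of $F$, in such a way that these parts exhaust $F$ as $g\to\infty$. Let $Z=V_{Q\setminus\Sigma}$.

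Pass to the ultraproduct, with its Loeb measure~\cite{loeb}. We obtain random subspaces $Z$ and $V_X$, for the pieces $X$ of $F$, in a Hermitian space over the ultrapower $\KK$ of $\C$. All events below are built by countably many operations from statements about finitely many of these subspaces, so they are measurable. By Lemma~\ref{lem:orth}(2), $Z$ is orthogonal to every $V_X$. By Proposition~\ref{prop:density} and Lemma~\ref{lem:orth}(3),
\begin{equation}\label{eq:some}
\text{almost surely }V_{Y_i}\neq0\text{ for some }i.
\end{equation}

If $R$ is the neighborhood of a nonseparating graph in $\Sigma$ with a fixed number $k$ of edges, then
\begin{equation}\label{eq:growth}
\EE\dim(V_R+Z)/Z\leq Ck .
\end{equation}
Indeed, there is room outside $\Sigma$ for $g/3k$ disjoint copies of $R$, and these are exchangeable with $R$. The dimensions of their spaces, each taken modulo all the others, add up to at most $n$.

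Let $W$ be the sum of the $V_X$ over the pieces $X\subset F'\cup P$. Let $e\subset P$ be an arc joining two different holes. A piece \emph{runs along} $e$ if it has a spine $B\subset P\cup F''$ such that $B\cap P=e$ and both $B\setminus e$ and $F''\setminus B$ are connected. We identify a piece with its spine. Let $\Phi(e)$ be the span of the functionals $\langle\,\cdot\,,z\rangle$ on $W$, where $z\in V_B$ and $B$ runs along $e$.

Each edge of such a $B$ has a dual closed curve in $F''$. So Lemma~\ref{lem:orth}(2) shows that $\Phi(e)$ vanishes on $V_X$ whenever $X\subset F'\cup P$ is disjoint from $e$.

\begin{lemma}\label{lem:split}
The following hold almost surely.
\begin{enumerate}
\item $\Phi(e^\pm_{ik})\subset\Phi(e^\pm_{ij})+\Phi(e^\pm_{jk})$ for $i<j<k$.
\item For $z\in V_{Y_i}$, the functional $\langle\,\cdot\,,z\rangle$ on $W$ lies in the sum of the six spaces $\Phi(e^\pm_{ij})$, $j=i+2,i+3,i+4$. It also lies in the sum of the six spaces $\Phi(e^\pm_{j,i+4})$, $j=i,i+1,i+2$.
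\end{enumerate}
\end{lemma}
\begin{proof}
Let $B\subset P\cup F''$ be a spine of a piece that meets $P$ in disjoint arcs. Call one of these arcs \emph{exposed} if, at each of its ends, at least one side borders the component of $F''\setminus B$ of infinite genus.

Given two exposed arcs, prolong them slightly into $F''$. For each of them draw in that component, one after another, infinitely many substitutes with the same endpoints. Put each substitute next to the previous one at both ends, and never disconnect the component. Let $B_{ab}$ use the $a$-th substitute for the first arc and the $b$-th for the second, with $B_{00}=B$.

Blocks of the same shape in this array are isomorphic nonseparating ribbon graphs. By~\eqref{eq:growth}, Lemma~\ref{lem:array} applies modulo $Z$. So, modulo $Z$, the space $V_B$ lies in a sum of spaces of pieces in which at least one of the two arcs has been replaced.

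For (1), let $B$ run along $e^\pm_{ik}$. Push the middle of this arc slightly into $F''$ at the hole $j$. The two resulting arcs are exposed. Each new piece either runs along one of them, or lies in $F''$ and contributes the zero functional.

For (2), take as a spine of $Y_i$ a rose with three nested petals $e^+_{ij}\cup e^-_{ij}$. Put its vertex just inside $F''$ at the hole $i$, and let the $j$-th petal dip into $F''$ at the hole $j$. The six arcs are linearly ordered at the vertex, and the first and the last are exposed. Replacing one of them exposes its neighbor. We repeat this until at most one arc is left. The second assertion is the mirror image.
\end{proof}

\subsubsection{Crosses}
A \emph{cross} is a nonseparating union of two theta graphs $A,B$ with four edges each, meeting transversely in a single interior point of an edge. There is only one such ribbon graph. The cross is \emph{live} if $V_A\not\perp V_B$, and \emph{dead} otherwise.

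A \emph{bouquet} of size $l$ is defined in the same way from theta graphs with $3l+1$ edges. Divide the uncrossed edges of each into consecutive triples. This gives $l$ crosses, which have in common only the tree formed by the two crossing edges.

Put $J=\lceil(\log g)^2\rceil$. Fix $J$ disjoint \emph{reference} crosses with nonseparating union in $Q$. For $c>0$, let $\mathcal E$ be the event that at least $cJ$ of them are live. The point of the next lemma is that its error term is $o(1/g)$, so that it can be summed over the whole surface.

\begin{lemma}\label{lem:bouquet}
For every $\varepsilon>0$ there is $c>0$ such that, for large $g$, we have $\PP(\mathcal E)\geq1-\varepsilon$ and the following holds. Suppose that a bouquet of size $l\leq J$ is disjoint from the reference crosses and that their union is nonseparating in $Q$. Then
\[
\PP(\mathcal E,\text{ all crosses of the bouquet are dead})\leq q(l):=4(1-c/2)^{l/16}+g^{-8/5}.
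\]
\end{lemma}
\begin{proof}
If $V_{Y_i}\neq0$, then by Lemmas~\ref{lem:orth}(1) and~\ref{lem:split}(2) it pairs nontrivially with a piece running along some $e^\pm_{ij}$. Here $j=i+2$ or $i+3$, since $e^\pm_{i,i+4}$ misses $Y_i$. Such an arc joins two different boundary components of $Y_i$, so the two pieces have spines that form a cross. By~\eqref{eq:some}, in the limit some cross of $F$ is almost surely live.

By symmetry, the probability that a given cross is live while $k$ further disjoint ones are dead is at most $1/(k+1)$. It follows that for some $k$, and for large $g$, the probability that $k$ disjoint crosses are all dead is less than $\varepsilon/2$. Put $c=1/2k$. Given that $\mathcal E$ fails, the first $k$ reference crosses are dead with probability at least $1/2$. Hence $\PP(\mathcal E)\geq1-\varepsilon$.

Now let $l$ be a power of two. Consider disjoint unions of bouquets of equal size, with $l$ crosses in total. Let $p(l)$ be the largest probability, for such a union, that $\mathcal E$ holds and all its crosses are dead. If the bouquets have size one, this probability is at most $(1-c/2)^l$, by exchangeability with the reference crosses.

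In general, divide every bouquet into two halves. Let $A$ consist of the first halves and the reference crosses, and let $B$ consist of the second halves and the reference crosses. The corresponding indicator functions have squared norm at most $p(l/2)$. By Lemma~\ref{lem:move}(1), pulling the halves apart changes the probability by at most $CJ^2g^{-1/2}p(l/2)$. After at most $\log_2l$ such steps the bouquets have size one. Thus
\[
p(l)\leq(1-c/2)^l+g^{-2/5}p(l/2).
\]
Four applications give $p(l)\leq4(1-c/2)^{l/8}+g^{-8/5}$ for $l\geq16$. For general $l$, round down to a power of two. The case $l<16$ is trivial.
\end{proof}

\begin{lemma}\label{lem:band}
Let $R\subset R'\subset Q$ be connected subsurfaces, with $R'$ obtained from $R$ by adding a band. Suppose that $R'$ misses the reference crosses, and that the complement of their union is connected and has genus at least $g/4$. If $R$ contains a theta graph with $6l$ edges that is nonseparating in $Q$, where $l\leq J$, then $\PP(\mathcal E,\ V_R=V_{R'})\leq q(l)$.
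\end{lemma}
\begin{proof}
Every component of the complement of the theta graph in $R$ touches both poles. Join the two feet of the band to the two poles by disjoint paths. This gives a new edge passing once through the band. Its two ends divide the old edges into at most two consecutive groups. So $3l$ of the old edges form a theta graph with the new one.

Extend the cocore of the band to a second theta graph with $3l+1$ edges. Draw the rest of it in the complement of $R'$ and of the reference crosses, without disconnecting that complement. We obtain a bouquet. For each of its crosses $A\cup B$ we have $V_A\subset V_{R'}$, and $V_B\perp V_R$ by Lemma~\ref{lem:orth}(2). So a live cross forces $V_R\neq V_{R'}$.
\end{proof}

\subsubsection{Planar subsurfaces}
We return to the limit. For an arc $\gamma\subset P$ from top to bottom, let $W_\gamma\subset W$ be spanned by the spaces of the pieces having a spine in $F'\cup\gamma$.

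\begin{lemma}\label{lem:line}
Almost surely, each $\Phi(e)$ has dimension one, and it is nonzero on $W_\gamma$ whenever $\gamma$ crosses $e$ exactly once.
\end{lemma}
\begin{proof}
There are arbitrarily large bouquets with one theta graph in $F'\cup\gamma$ and the other in $F''\cup e$. So the second assertion follows from Lemma~\ref{lem:bouquet}. It remains to show that $\EE\dim\Phi(e)\leq1$.

In genus $g$, let $w(i,b)$ be the expected dimension of $V_R$ for a connected nonseparating $R\subset Q$ of genus $i$ with $b$ boundary components. If $i+b\leq g/2-2$, then $Q$ contains two disjoint copies of $R$ with orthogonal spaces. So $w(i,b)\leq n/2<g$.

Take finitely many pieces in $F'\cup P$ and finitely many running along $e$. Let $\varrho$ be the rank of the pairing between the two sums. The first pieces lie in a compact connected subsurface $R'\subset F'\cup P$, nonseparating in $Q$, in which $e$ joins two different boundary components. Let $b$ be the number of its boundary components. The spaces of the second pieces are orthogonal to $V_{R'\setminus e}$. This remains true if we add handles to $R'$, which does not change the law of $\varrho$. Hence
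\[
w(i,b)-w(i,b-1)\geq\EE\varrho
\]
for all $i$ from some constant up to $g/2$. For a given $\varepsilon$, Lemma~\ref{lem:band} also gives
\[
w(i+1,b-1)-w(i,b)\geq1-2\varepsilon
\]
for $i$ in a range of the same kind. Summing, we get $(g/2-O(1))(\EE\varrho+1-2\varepsilon)\leq g$. So $\EE\varrho\leq1$ in the limit.
\end{proof}

Let $R_m\subset P$ be the convex disk around the holes $1,\dots,m-1$. It is the neighborhood of a theta graph with $m$ edges, and $-\chi(R_m)=m-2$.

\begin{proposition}\label{prop:planar}
In the limit, $\PP(\dim V_{R_m}\geq m-2)\to1$ as $m\to\infty$.
\end{proposition}
\begin{proof}
STEP 1: coordinates. Choose a generator $a_j$ of each $\Phi(e_j)$. Together these map $W$ to the space $E$ of finitely supported sequences in $\KK$, with basis $z_1,z_2,\dots$. By Lemma~\ref{lem:line}, $W_{\gamma_j}$ maps onto $\KK z_j$. We denote images in $E$ by a bar.

By Lemmas~\ref{lem:split}(1) and~\ref{lem:line}, $\Phi(e^\pm_{ij})$ is spanned by a combination of $a_{i+1},\dots,a_j$ with all coefficients nonzero. The same lemmas show that these combinations are compatible as $i,j$ vary. So we can scale the $a_j$, and find $x_j\in\KK^*$, such that
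\[
\Phi(e^+_{ij})=\KK\sum_{i<k\leq j}a_k,\qquad \Phi(e^-_{ij})=\KK\sum_{i<k\leq j}x_ka_k .
\]
Put $\partial^+=\sum a_k$, $\partial^-=\sum x_ka_k$ and $H=\ker\partial^+\cap\ker\partial^-\subset E$. A piece in $P$ can be moved off $e^\pm_{0j}$ for large $j$. So $\overline V_P\subset H$. We shall prove equality.

STEP 2: one piece. Suppose that $V_{Y_i}\neq0$. To ease notation, number the four coordinates $i+1,\dots,i+4$ by $1,\dots,4$. Let $H'$ be the part of $H$ supported on them, so that $\overline V_{Y_i}\subset H'$.

By Lemma~\ref{lem:split}(2), pairing with $V_{Y_i}$ gives functionals on $E$. By Lemma~\ref{lem:orth}(1), they have rank at least two on $\overline V_{Y_i}$. If $x_1=x_2$, the first list of six arcs shows that they kill $z_1-z_2\in H'$. If $x_3=x_4$, the second list shows that they kill $z_3-z_4\in H'$. Now $\dim H'=3$ if all four $x_k$ are equal, and $\dim H'=2$ otherwise. In either case, one of these equalities would leave rank at most one. We conclude that
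\begin{equation}\label{eq:piece}
x_1\neq x_2,\qquad x_3\neq x_4,\qquad \overline V_{Y_i}=H' .
\end{equation}

STEP 3: half twists. A half twist exchanging the holes $i$ and $i+1$ extends over $F''$ to a homeomorphism of $F$, which preserves the law of the $V_X$. It preserves $W$ and $V_P$. It and its inverse send each $e_j$ to some $e^\pm_{kl}$, so it preserves the quotient $E$. It fixes $e^\pm_{0j}$ for large $j$, so it preserves $\partial^\pm$ up to scalars. It fixes $\gamma_j$ for $j\neq i+1$.

For one of the two directions of twisting, $\gamma_{i+1}$ is sent to the arc $\gamma'$ that goes down through $e_i$, up through $e_{i+1}$, and down through $e_{i+2}$. This arc misses the other $e_j$, and also $e^+_{i,i+2}$ and $e^-_{i-1,i+1}$. So the vector of $\overline W_{\gamma'}$ on which $\partial^+=1$ is
\begin{equation}\label{eq:hurwitz}
z'=z_i-\frac{x_i}{x_{i+1}}(z_{i+1}-z_{i+2}).
\end{equation}

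STEP 4: equality. Let $\Xi=H/\overline V_P$, and extend the quotient map to a linear map $\xi:E\to\Xi$. Define dilations of $\Xi$ by
\[
f_j(u)=\frac{u+\xi(z_j)}{\partial^-z_j},\qquad d_j=f_{j+1}^{-1}f_j .
\]
Up to affine isomorphism, the sequence $(d_j)$ does not depend on the choices of $\xi$ and of the scalars. By~\eqref{eq:hurwitz}, the half twist replaces $f_{i+1}$ by $f_{i+2}f_{i+1}^{-1}f_i$. So it replaces $(d_i,d_{i+1})$ by $(d_i^{-1}d_{i+1}d_i,d_i)$.

In the situation of~\eqref{eq:piece}, $\xi$ vanishes on $H'$. Hence there are $u,v\in\Xi$ with $\xi(z_k)=x_kv-u$, that is $f_k(u)=v$, for those four coordinates. Then $d_1$ and $d_3$ have ratios different from $1$, and both fix $u$. By~\eqref{eq:some}, Lemma~\ref{lem:dil} applies.

So almost surely there are $u,v$ with $\xi(z_k)=x_kv-u$ for all $k$. This means that $\xi$ vanishes on $H$. Therefore $\overline V_P=H$.

STEP 5: finite $m$. Given $\varepsilon$, take $c$ from Lemma~\ref{lem:bouquet} and then a large $m_0$. For each $j>m_0$, form a bouquet of size $\lfloor(j-1)/3\rfloor$ from edges of the spine of $R_j$ and a theta graph in $F''\cup e_j$. A live cross in it gives a vector of $\overline V_{R_j}$ whose last nonzero coordinate is the $j$-th. If $m_0$ is large, then with probability at least $1-2\varepsilon$ this happens for all $j>m_0$.

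The part of $H$ supported on the first $m_0$ coordinates has dimension at least $m_0-2$. By Step 4, for large $m$ it lies in $\overline V_{R_m}$ with probability at least $1-\varepsilon$. When both events occur, $\dim\overline V_{R_m}\geq m-2$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:vhs}}
Cut $S$ along a separating curve into $S_1$ and $S_2$, of genera $\lfloor g/2\rfloor$ and $\lceil g/2\rceil$. Place $X_0$ and the reference crosses in $S_2$. We claim that
\begin{equation}\label{eq:half}
\lim\PP\big(\dim V_{S_1}\geq-\chi(S_1)\big)=1 .
\end{equation}

Choose a spine of $S_1$ containing a theta graph with $6J$ edges. Start from the neighborhood $R_m$ of $m$ of these edges, add the rest of them one at a time, and then add the remaining bands of $S_1$. There are fewer than $2g$ steps, and each raises $-\chi$ by one. By Lemma~\ref{lem:band}, the probability that some step does not raise the dimension is at most
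\[
\varepsilon+\sum_{j\geq m}4(1-c/2)^{\lfloor j/6\rfloor/16}+2g\big(4(1-c/2)^{J/16}+g^{-8/5}\big).
\]
The last term tends to zero, and the sum is small when $m$ is large. Together with Proposition~\ref{prop:planar}, this proves~\eqref{eq:half}.

The same argument applies to $S_2$, with a piece $X_0'\subset S_1$ in the role of $X_0$. Let $p>0$ be the proportion of $x\in\Mod(S)/\Gamma$ for which $xX_0$ is active. By Proposition~\ref{prop:density}, both $xX_0$ and $xX_0'$ are active for a proportion at least $c_1p$. By~\eqref{eq:half}, one of the two dimension bounds fails for only a proportion $o(p)$ of such $x$. So both bounds hold for some $x$.

By Lemma~\ref{lem:orth}(2), the spaces $V_{S_1}$ and $V_{S_2}$ are orthogonal for a nondegenerate form. Hence
\[
n\geq\dim V_{S_1}+\dim V_{S_2}\geq-\chi(S_1)-\chi(S_2)=2g-2 .
\]
This contradicts $n\leq2g-3$. \qed

\section{Homomorphisms $\Gamma\to\GL(n,\C)$}

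We need two general theorems about a smooth quasi-projective variety $M$.

\begin{theorem}[{\cite[Theorem 10.5]{moch}}]\label{thm:moch}
Every connected component of ${\rm Hom}(\pi_1M,\GL(n,\C))$ contains the monodromy of a polarized complex variation of Hodge structure.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{eg}}]\label{thm:eg}
Let $\phi$ be an irreducible representation of $\pi_1M$ with determinant of finite order and quasi-unipotent monodromy at infinity. Suppose that $\phi$ is cohomologically rigid, as is the case when $H^1(\pi_1M;{\rm End}\,\phi)=0$. Then $\phi$ is conjugate to a representation over the ring of integers of a number field.
\end{theorem}

\subsubsection{Proof of Theorem~\ref{thm:1}}
We may assume that $\Gamma$ is normal and lies in the level three subgroup. Then $M_\Gamma$ is a smooth quasi-projective variety with fundamental group $\Gamma$.

Let $n\leq2g-3$. By Theorems~\ref{thm:moch} and~\ref{thm:vhs}, every component of ${\rm Hom}(\Gamma,\GL(n,\C))$ contains a unitary representation. Its conjugacy class is closed because it is semisimple. The class is also open, by Weil's rigidity criterion and Theorem~\ref{thm:h1}. So the class is the whole component. Thus every representation of dimension at most $2g-3$ is conjugate to a unitary one, and we may assume that $\phi$ is irreducible.

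By Theorem~\ref{thm:h1}, the determinant of $\phi$ has finite order and $H^1(\Gamma;{\rm End}\,\phi)=0$. The loops at infinity are multitwists, so they act quasi-unipotently. By Theorem~\ref{thm:eg}, we may take the entries of $\phi$ to be integers of a number field. All Galois conjugates of $\phi$ have dimension $n$, so they are bounded. Hence the image of $\phi$ is finite. \qed

\section{Homomorphisms to $\Aut(F_n)$ and $\Out(F_n)$}

\subsubsection{Proof of Corollary~\ref{cor}}
As in~\cite{k}, compose with the action on $H_1(F_n;\Z)$. By Theorem~\ref{thm:1}, a subgroup $\Gamma'$ of finite index maps into the kernel of this action. In both cases that kernel is residually torsion-free nilpotent~\cite{bl}. A nontrivial finitely generated subgroup of it therefore maps onto $\Z$. Since $H^1(\Gamma';\C)=0$ by Theorem~\ref{thm:h1}, the image of $\Gamma'$ is trivial. \qed

\begin{thebibliography}{99}

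\bibitem{bl} H. Bass, A. Lubotzky, \emph{Linear-central filtrations on groups}, Contemp. Math. 169 (1994), 45--98.

\bibitem{nef} T. Bauer, F. Campana, T. Eckl, S. Kebekus, T. Peternell, S. Rams, T. Szemberg, L. Wotzlaw, \emph{A reduction map for nef line bundles}, in Complex Geometry (G\"ottingen, 2000), Springer, 2002, 27--36.

\bibitem{brev} T. Brevidelli, \emph{On the kernels of mapping class group representations of dimension at most $g(g-1)$}, arXiv:2612.01997.

\bibitem{b} M. Bridson, \emph{Semisimple actions of mapping class groups on CAT(0) spaces}, London Math. Soc. Lecture Note Ser. 368 (2010), 1--14.

\bibitem{ck} E. Cattani, A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982), 101--115.

\bibitem{del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, Progr. Math. 67 (1987), 1--19.

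\bibitem{eg} H. Esnault, M. Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018), 4279--4292.

\bibitem{flm} B. Farb, A. Lubotzky, Y. Minsky, \emph{Rank-1 phenomena for mapping class groups}, Duke Math. J. 106 (2001), 581--597.

\bibitem{fm} B. Farb, D. Margalit, \emph{A Primer on Mapping Class Groups}, Princeton Univ. Press, 2012.

\bibitem{fh} J. Franks, M. Handel, \emph{Triviality of some representations of ${\rm MCG}(S_g)$ in $\GL(n,\C)$, ${\rm Diff}(S^2)$ and ${\rm Homeo}(\mathbb T^2)$}, Proc. Amer. Math. Soc. 141 (2013), 2951--2962.

\bibitem{ff} O. Fujino, T. Fujisawa, \emph{Variations of mixed Hodge structure and semipositivity theorems}, Publ. Res. Inst. Math. Sci. 50 (2014), 589--661.

\bibitem{gkm} A. Gibney, S. Keel, I. Morrison, \emph{Towards the ample cone of $\oM_{g,n}$}, J. Amer. Math. Soc. 15 (2002), 273--294.

\bibitem{gk} R. Gohm, C. K\"ostler, \emph{Noncommutative independence from the braid group $\mathbb B_\infty$}, Comm. Math. Phys. 289 (2009), 435--482.

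\bibitem{gglr} M. Green, P. Griffiths, R. Laza, C. Robles, \emph{Period mappings and properties of the augmented Hodge line bundle}, arXiv:1708.09523.

\bibitem{h83} J. Harer, \emph{The second homology group of the mapping class group of an orientable surface}, Invent. Math. 72 (1983), 221--239.

\bibitem{h85} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985), 215--249.

\bibitem{kszz} J. Kaufmann, N. Salter, Z. Zhang, X. Zhong, \emph{Linear representations of the mapping class group of dimension at most $3g-3$}, arXiv:2507.11365.

\bibitem{kw} I. Kim, X. Wan, \emph{Dimensions and rigidity of complex representations of mapping class groups}, arXiv:2612.25682.

\bibitem{k} M. Korkmaz, \emph{Low-dimensional linear representations of mapping class groups}, arXiv:1104.4816.

\bibitem{ll} A. Landesman, D. Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024), 823--897.

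\bibitem{loeb} P. Loeb, \emph{Conversion from nonstandard to standard measure spaces and applications in probability theory}, Trans. Amer. Math. Soc. 211 (1975), 113--122.

\bibitem{loo} E. Looijenga, \emph{Prym representations of mapping class groups}, Geom. Dedicata 64 (1997), 69--83.

\bibitem{mstw} J. Matou\v sek, E. Sedgwick, M. Tancer, U. Wagner, \emph{Untangling two systems of noncrossing curves}, Israel J. Math. 212 (2016), 37--79.

\bibitem{moch} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).

\bibitem{nori} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 305--344.

\bibitem{rn} C. Ryll-Nardzewski, \emph{On stationary sequences of random variables and the de Finetti's equivalence}, Colloq. Math. 4 (1957), 149--156.

\bibitem{schmid} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.

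\end{thebibliography}

\end{document}
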